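\documentclass{article}

\usepackage{fullpage, amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{thmtools, thm-restate}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Corollary, sibling=theorem]{corollary}
\declaretheorem[name=Lemma, sibling=theorem]{lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Col}{\mathrm{Col}}
\DeclareMathOperator{\Top}{top}

\title{Seginer's Theorem Extends to All Symmetric Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classic theorem of Seginer (CPC'00) says that the expected spectral norm of a matrix with i.i.d.\ mean zero entries is within a constant factor of the expected length of its longest row or column. Nothing else is assumed about the entries, so the theorem covers sparse and heavy-tailed matrices. Its known counterparts for general $\ell_p \to \ell_q$ norms, and for tensors, require the moments of the entries to grow regularly, which rules out both cases.

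We remove this requirement. For an arbitrary mean zero distribution, we bound the expected $\ell_p \to \ell_q$ norm for all $1 \le p,q \le \infty$, and we prove a lower bound that matches up to a universal constant. The same holds for the operator norm between any two symmetric normed spaces, and for injective norms of tensors of any fixed order. The Euclidean case of the tensor bound answers a question of Lucca and Pesenti.
\end{abstract}

\section{Introduction}
Bounding the norm of a random matrix is a recurring step in dimensionality reduction, spectral graph theory and convex geometry. The basic model is an $m \times n$ matrix $X$ with i.i.d.\ mean zero entries. Write $X_{i\cdot}$ for its rows, $X_{\cdot j}$ for its columns, and $\asymp$ for equality up to universal constant factors. For the spectral norm, Seginer~\cite{Seginer} proved that
\begin{gather}
\label{eq:seginer}
\E \|X\|_{2 \to 2} \asymp \E \max_i \|X_{i\cdot}\|_2 + \E \max_j \|X_{\cdot j}\|_2 .
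\end{gather}
The constants do not depend on the distribution of the entries. That distribution may therefore change with $m$ and $n$, as it does for the centered adjacency matrix of a sparse random bipartite graph, or for the sparse matrix in the Fast Johnson-Lindenstrauss transform~\cite{AC}.

Many applications call for other norms, such as $\|X\|_{p \to q} = \sup_{\|t\|_p \le 1} \|Xt\|_q$ or the largest spectral norm of a $k \times l$ submatrix, and others call for tensors. This raises the problem of finding a version of \eqref{eq:seginer} in these settings that is equally free of assumptions. Previous work follows two lines: 1) general norms for well-behaved distributions, and 2) the Euclidean norm for sparse distributions.

\paragraph{General Norms.}
For Gaussian entries, Chevet's inequality~\cite{Chevet} determines the expected operator norm between any two normed spaces. There are versions for exponential~\cite{ALLPT} and Weibull~\cite{LSWeibull} entries, and bounds for bounded entries go back to Bennett, Goodman and Newman~\cite{BGN}. The closest result to ours is by Lata{\l}a and Strzelecka~\cite{LS}. With $p^*$ the H\"older conjugate of $p$ and $\operatorname{Log} x = \max\{1,\ln x\}$, they showed that $\E\|X\|_{p \to q}$ is comparable to
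\begin{gather}
\label{eq:ls}
m^{1/q} \sup_{\|t\|_p \le 1} \|\langle X_{1\cdot},t\rangle\|_{L_{\min\{q, \operatorname{Log} m\}}} + n^{1/p^*} \sup_{\|s\|_{q^*} \le 1} \|\langle X_{\cdot 1},s\rangle\|_{L_{\min\{p^*, \operatorname{Log} n\}}},
\end{gather}
provided that $\|X_{11}\|_{L_{2\rho}} \le \alpha \|X_{11}\|_{L_\rho}$ for all $\rho \ge 1$. Their constants depend on $\alpha$. This parameter is infinite for polynomial tails and tends to infinity as the matrix gets sparser, so sparse matrices have needed separate arguments, see e.g.~\cite[Section 7]{NPS}.

One may also condition on the magnitudes $|X_{ij}|$, replace the signs by Gaussians, and use bounds for Gaussian matrices with a variance profile~\cite{APSS,PT}. The resulting constants depend on $p$ and $q$, and the replacement itself can be lossy. For a sign matrix of density $1/n$ and $p=q=2$, it increases the norm from order $\sqrt{\ln n/\ln \ln n}$ to order $\sqrt{\ln n}$.

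\paragraph{Sparse Matrices and Tensors.}
The spectral norm of a sparse random graph is commonly bounded by the light and heavy pairs argument of Kahn and Szemer\'edi~\cite{FKS,FO}. For sparse tensors, Zhou and Zhu~\cite{ZZ} obtained bounds with additional logarithmic factors. Lucca and Pesenti~\cite{LP} recently gave sharper bounds for sparse tensors, and deduced a Seginer-type theorem for the Euclidean injective norm under a moment equivalence assumption. They left open whether a full analogue of \eqref{eq:seginer} holds for tensors without that assumption.

\paragraph{Our Contributions.}
We solve the problem for every mean zero distribution and for all \emph{symmetric} norms, i.e.\ norms that are invariant under permutations and sign changes of the coordinates. For an array $z$, let $\Top_k(z)$ be the vector of the $k$ largest absolute values of its entries, in non-increasing order. We show that for symmetric norms $E$ on $\Reals^n$ and $F$ on $\Reals^m$,
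\begin{equation}
\label{eq:our}
\begin{split}
\E\|X\|_{E \to F} \asymp{}& \sup_{\|t\|_E \le 1} \E\|Xt\|_F + \E \sup_{\|t\|_E \le 1} \big\|\Top_m\big((X_{ij}t_j)_{i,j}\big)\big\|_F \\
&+ \sup_{\|s\|_{F^*} \le 1} \E\|X^Ts\|_{E^*} + \E \sup_{\|s\|_{F^*} \le 1} \big\|\Top_n\big((s_iX_{ij})_{i,j}\big)\big\|_{E^*}.
\end{split}
\end{equation}
The first term on each line concerns one fixed vector, as in \eqref{eq:ls}. The second involves no matrix-vector product and depends only on the sorted entries of each column or row. For $\ell_p \to \ell_q$ with $p \le q$, the formula reads
\begin{gather}
\label{eq:ourpq}
\E\|X\|_{p \to q} \asymp \sup_{\|t\|_p \le 1} \E\|Xt\|_q + \sup_{\|s\|_{q^*} \le 1} \E\|X^Ts\|_{p^*} + \E \max_j \|X_{\cdot j}\|_q + \E \max_i \|X_{i\cdot}\|_{p^*}.
\end{gather}
Compared to \eqref{eq:ls}, there is no assumption on the moments, and the constants depend on nothing. If the constants may depend on $p$ and $q$, then the last two terms alone suffice whenever $p \le 2 \le q$. For square matrices, they suffice if and only if $p \le q$.

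The proof works for tensors of any order $d$, with a constant that is exponential in $d$. In particular, the expected Euclidean injective norm is comparable to the expected length of the longest fiber, which answers the question from~\cite{LP}. The next section sets up the tensor notation and states the results in that generality.

\section{Injective Norms of Random Tensors}
Let $d \ge 2$. For $\nu \in [d] = \{1,\dots,d\}$, let $\|\cdot\|_{F_\nu}$ be a symmetric norm on $\Reals^{n_\nu}$ and let $B_\nu$ be the unit ball of its dual. The injective norm of $X \in \Reals^{n_1 \times \dots \times n_d}$ is
\[
\|X\| = \sup_{t^1 \in B_1, \dots, t^d \in B_d} \langle X, t^1 \otimes \dots \otimes t^d \rangle .
\]
For $d=2$, $F_1 = F$ and $F_2 = E^*$, this is $\|X\|_{E \to F}$. For $x \in \Reals^n$ we write $x^* = \Top_n(x)$. We use freely that the dual of a symmetric norm is symmetric, and that $x^* \le y^*$ coordinatewise implies $\|x\|_F \le \|y\|_F$ for symmetric $F$.

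Let $X^{(\nu)}$ be $X$ arranged as a matrix whose rows are indexed by the $\nu$'th index and whose columns are indexed by the tuple $j$ of all other indices. Its columns are the \emph{fibers} of $X$ in direction $\nu$. With $T_\nu = \{\bigotimes_{\mu \ne \nu} t^\mu : t^\mu \in B_\mu\}$, we have
\begin{gather}
\label{eq:unfold}
\|X\| = \sup_{t \in T_\nu} \|X^{(\nu)} t\|_{F_\nu}.
\end{gather}
Our bounds are in terms of the two quantities
\[
W_\nu = \sup_{t \in T_\nu} \E \|X^{(\nu)} t\|_{F_\nu}, \qquad
H_\nu(X) = \sup_{t \in T_\nu} \big\| \Top_{n_\nu}\big( (X^{(\nu)}_{ij} t_j)_{i,j} \big) \big\|_{F_\nu}.
\]
Throughout, $C$ denotes a universal constant whose value may change between occurrences.

\paragraph{Analysis Sketch.}
Our starting point is the analysis of the Fast Johnson-Lindenstrauss transform by Fandina, H{\o}gsgaard and Larsen~\cite{FHL}. They study the contributions of the rows of a sparse i.i.d.\ matrix applied to one fixed vector. After reducing to flat vectors by convexity, they avoid charging every row for the largest contribution. For each dyadic level they bound the \emph{number} of rows that reach it, by a union bound over sets of rows.

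We count in the same way, but we let a row be counted several times. Consider a matrix with $m$ rows, a vector $t$ and a set of $k$ rows. Choose a level $\lambda$ that $|\langle X_{i\cdot},t\rangle|$ exceeds with probability about $k/m$. In each row, add up the terms $X_{ij}t_j$ one by one, and restart from zero whenever the sum leaves $[-\lambda,\lambda]$. For any symmetric distribution, the $k$ rows together restart more than $Kk$ times with probability only about $(k/m)^{Kk}$. This is small enough for a union bound over the $k$ rows, and also over all $t$ that take no more bits to describe than those rows do. The terms causing a restart are few, and $H_\nu$ pays for them. The other terms add up to $O(Kk\lambda)$, and $W_\nu$ pays for them. For the parts of $t$ that take more bits to describe, we exchange the roles of rows and columns.

Several ingredients are classical. The restarts come from the proof of the Hoffmann-J{\o}rgensen inequality~\cite{HJ} and its refinement by Klass and Nowicki~\cite{KN}. Setting aside a few large terms is in the spirit of~\cite{FKS}, and multiscale decompositions of test vectors are standard, see e.g.~\cite{Latala}.

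\paragraph{Upper Bound.}
Carrying out this plan gives our main result.

\begin{theorem}
\label{thm:upper}
Let $X$ have i.i.d.\ mean zero entries. Then
\[
\E\|X\| \le C^d \sum_{\nu=1}^d \big(W_\nu + \E H_\nu(X)\big).
\]
If the entries are also symmetric, then for every integer $u \ge 1$, with probability at least $1 - (\min_\nu n_\nu)^{-u}/48$,
\begin{gather}
\label{eq:whp}
\|X\| \le 6^d d u \sum_{\nu=1}^d \big(5000\, W_\nu + 8 H_\nu(X)\big).
\end{gather}
\end{theorem}

\paragraph{Lower Bound.}
The quantity $H_\nu$ may collect many entries from one row, and it ignores all cancellation. One could thus suspect that it overestimates the norm. In expectation it does not.

\begin{theorem}
\label{thm:lower}
Let $X$ have i.i.d.\ mean zero entries. Then $\E\|X\| \ge \max\{W_\nu, \E H_\nu(X)/4\}$ for every $\nu \in [d]$.
\end{theorem}

For $d=2$, the two theorems give \eqref{eq:our}. We record what they say about $\ell_p$ norms. Parts (b) and (c) below leave out $p=1$ and $q=\infty$, where $\|X\|_{p\to q}$ equals $\max_j \|X_{\cdot j}\|_q$ and $\max_i \|X_{i\cdot}\|_{p^*}$, respectively.

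\begin{corollary}
\label{cor:matrix}
Let $X$ be an $m \times n$ matrix with i.i.d.\ mean zero entries and let $1 \le p,q \le \infty$. Put $\Col = \E\max_j \|X_{\cdot j}\|_q$ and $\Row = \E\max_i \|X_{i\cdot}\|_{p^*}$.
\begin{enumerate}
\item[(a)] If $p \le q$, then \eqref{eq:ourpq} holds. If $p>q$ and $1/r = 1/q-1/p$, then it holds with its last two terms replaced by
\[
\E \max_{k_1+\dots+k_n = m} \Big(\sum_j \|\Top_{k_j}(X_{\cdot j})\|_q^r\Big)^{1/r} + \E \max_{l_1+\dots+l_m = n} \Big(\sum_i \|\Top_{l_i}(X_{i\cdot})\|_{p^*}^r\Big)^{1/r},
\]
where the maxima are over non-negative integers.
\item[(b)] If $1<p \le 2 \le q<\infty$, then $\max\{\Col,\Row\} \le \E\|X\|_{p \to q} \le C\big(q^{1/p^*}\Col + (p^*)^{1/q}\Row\big)$.
\item[(c)] If $m=n$ and $1<p \le q<\infty$, then $\max\{\Col,\Row\} \le \E\|X\|_{p \to q} \le C\sqrt{\max\{p^*,q\}}\,(\Col+\Row)$. For every $p>q$, the ratio $\E\|X\|_{p \to q}/(\Col+\Row)$ is unbounded over square matrices.
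\end{enumerate}
\end{corollary}

\begin{corollary}
\label{cor:tensor}
Let $X$ have i.i.d.\ mean zero entries and let $F_\nu = \ell_{q_\nu}$ with $2 \le q_\nu < \infty$. Let $M_\nu$ be the largest $\ell_{q_\nu}$ norm of a fiber in direction $\nu$. Then
\[
\max_\nu \E M_\nu \le \E\|X\| \le C^d \sum_{\nu=1}^d \sqrt{q_\nu}\, \E M_\nu .
\]
\end{corollary}

Section~\ref{sec:upper} proves Theorem~\ref{thm:upper} and then derives the corollaries by evaluating $W_\nu$ and $H_\nu$. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Upper Bound}
\label{sec:upper}
The proof of Theorem~\ref{thm:upper} needs a small family of test vectors, a bound on a set of rows that survives a union bound over this family, and a way of turning quantiles into $W_\nu$. We state one lemma for each purpose and prove them in Section~\ref{sec:upperin}. We begin with three standard inequalities.

\begin{lemma}[{\cite[Lemma 6.3, Propositions 2.3 and 6.8]{LT}}]
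\label{lem:standard}
Let $\xi_1,\dots,\xi_N$ be independent integrable random vectors in a finite-dimensional normed space, and let $S_l = \xi_1+\dots+\xi_l$.
\begin{enumerate}
\item[(a)] (Symmetrization.) If the $\xi_j$ have mean zero and the $\eps_j$ are independent random signs, independent of the $\xi_j$, then $\frac12 \E\|\sum_j \eps_j\xi_j\| \le \E\|S_N\| \le 2\E\|\sum_j \eps_j \xi_j\|$.
\item[(b)] (L\'evy.) If the $\xi_j$ are symmetric, then $\Pr[\max_l \|S_l\| > \lambda] \le 2\Pr[\|S_N\|>\lambda]$ for all $\lambda \ge 0$.
\item[(c)] (Hoffmann-J{\o}rgensen.) If the $\xi_j$ are symmetric and $\Pr[\|S_N\|>\lambda] \le 1/24$, then $\E\|S_N\| \le 6\lambda + 6\E\max_j\|\xi_j\|$.
\end{enumerate}
\end{lemma}

Our test vectors are flat on blocks of doubling sizes. In dimension $n$, let $L = \lfloor \log_2 n \rfloor$, and for $a=0,\dots,L$ let
\[
P_a = \{i \in [n] : 2^a \le i < 2^{a+1}\}, \qquad h_n(a) = 2^a \log_2(16n/2^a).
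\]
A \emph{staircase} is a vector $t \in \Reals^n$ together with a partition of $[n]$ into \emph{blocks} $I_0,\dots,I_L$, such that $|I_a|=|P_a|$ and $|t_i| = 2^{-v_a}$ for $i \in I_a$. Here $0=v_0 \le v_1 \le \dots \le v_L$ are integers with $v_a \le 2a$. The \emph{$a$-head} of the staircase is the vector that agrees with $t$ on $I_0 \cup \dots \cup I_a$ and is zero elsewhere.

\begin{restatable}{lemma}{lemstair}
\label{lem:stair}
Let $B$ be the unit ball of a symmetric norm on $\Reals^n$.
\begin{enumerate}
\item[(a)] Every $x \in B$ is a convex combination of vectors in $6B$ that are positive multiples of staircases.
\item[(b)] The function $h_n$ is increasing and $h_n(a) \ge \log_2(16n)+a$. Over all staircases, there are at most $2^{h_n(a)}$ different blocks $I_a$ and at most $2^{3h_n(a)}$ different $a$-heads.
\end{enumerate}
\end{restatable}

The next lemma is the counting step. Note that it involves no moments, and that its failure probability decays exponentially in the number $M$ of entries that we are willing to set aside.

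\begin{restatable}{lemma}{lemcount}
\label{lem:count}
Let $\xi_{ij}$, for $i \in I$ and $j \in [N]$, be independent symmetric real random variables, where $1 \le |I| \le k$. Let $\lambda \ge 0$ satisfy $\Pr[|\sum_j \xi_{ij}|>\lambda] \le \eta$ for all $i \in I$. Then for every integer $M \ge k$, with probability at least $1-(8\eta)^M$ there is a set $R \subseteq I \times [N]$ with $|R| \le M$ and
\[
\sum_{i \in I} \Big|\sum_j \xi_{ij}\Big| \le (M+k)\lambda + \sum_{(i,j) \in R} |\xi_{ij}| .
\]
\end{restatable}

We will take $\lambda$ to be a quantile. For a real random variable $Y$ and $0<\eta<1$, let $Q_Y(\eta)$ be the smallest $\lambda \ge 0$ with $\Pr[|Y|>\lambda] \le \eta$. The following is a simple case of known estimates for symmetric norms of independent sequences~\cite{MS}.

\begin{restatable}{lemma}{lemquantile}
\label{lem:quantile}
Let $Y_1,\dots,Y_n$ be independent copies of $Y$ and let $y_i = Q_Y(i/(256n))$ for $i \in [n]$. Then $\|y\|_F \le 512\, \E\|(Y_1,\dots,Y_n)\|_F$ for every symmetric norm $F$ on $\Reals^n$.
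\end{restatable}

\paragraph{Proof of Theorem~\ref{thm:upper}.}
\begin{proof}
Assume first that the entries are symmetric, and let $K = 4du$. By Lemma~\ref{lem:stair}(a) and multilinearity,
\begin{gather}
\label{eq:net}
\|X\| \le 6^d \sup\, \langle X, t^1 \otimes \dots \otimes t^d\rangle,
\end{gather}
where the supremum is over $t^\nu \in B_\nu$ that are positive multiples of staircases. Denote the blocks of $t^\nu$ by $I^\nu_a$. By the heads of $t^\nu$ we mean the same multiples of the heads of its staircase.

\subsubsection*{Splitting the Sum.}
The boxes $I^1_{a_1} \times \dots \times I^d_{a_d}$ partition the entries of $X$. Assign each box to the pair $(\nu,a_\nu)$, where $\nu$ is the smallest index that maximizes $h_{n_\nu}(a_\nu)$. A box with $a_\nu=a$ is then assigned to $(\nu,a)$ exactly when
\[
h_{n_\mu}(a_\mu) < h_{n_\nu}(a) \text{ for all } \mu<\nu \qquad\text{and}\qquad h_{n_\mu}(a_\mu) \le h_{n_\nu}(a) \text{ for all } \mu>\nu.
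\]
As $h_{n_\mu}$ is increasing, the permitted values of $a_\mu$ form either the empty set or a range $\{0,\dots,b_\mu\}$. The number $b_\mu$ does not depend on the test vectors, and $h_{n_\mu}(b_\mu) \le h_{n_\nu}(a)$. Let $w^{\nu,a}$ be the tensor product over $\mu \ne \nu$ of the $b_\mu$-heads of the $t^\mu$, or zero if one of the ranges is empty. Grouping the boxes gives
\begin{gather}
\label{eq:split}
\langle X, t^1 \otimes \dots \otimes t^d\rangle = \sum_{\nu=1}^d A_\nu, \qquad A_\nu = \sum_a \sum_{i \in I^\nu_a} t^\nu_i \big(X^{(\nu)} w^{\nu,a}\big)_i .
\end{gather}
By Lemma~\ref{lem:stair}(b), the pair $(I^\nu_a, w^{\nu,a})$ takes at most $2^{(3d-2)h_{n_\nu}(a)}$ values as the test vectors vary, if we identify positive multiples of $w^{\nu,a}$.

\subsubsection*{The Good Event.}
For a direction $\nu$ and a deterministic vector $w$, write $Q_w$ for $Q_Y$ with $Y = (X^{(\nu)}w)_1$. Fix $(\nu,a)$ and a possible value $(I,w)$ of $(I^\nu_a,w^{\nu,a})$. We apply Lemma~\ref{lem:count} to $\xi_{ij} = X^{(\nu)}_{ij}w_j$ with
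\[
k = 2^a, \qquad M = K2^a, \qquad \eta = \frac{2^a}{128 n_\nu}, \qquad \lambda = Q_w(\eta).
\]
Except with probability $(8\eta)^M = 2^{-Kh_{n_\nu}(a)}$, there is a set $R$ of at most $K2^a$ positions in the rows $I$ such that
\begin{gather}
\label{eq:good}
\sum_{i \in I} \big|(X^{(\nu)}w)_i\big| \le (K+1)2^a\, Q_w\Big(\frac{2^a}{128n_\nu}\Big) + \sum_{(i,j) \in R} \big|X^{(\nu)}_{ij}w_j\big| .
\end{gather}
This statement is unchanged when $w$ is multiplied by a positive number. Call $X$ \emph{good} if such a set exists for all $\nu$, all $a$ and all possible $(I,w)$. Since $K-(3d-2) \ge du+2$, a union bound and Lemma~\ref{lem:stair}(b) show that $X$ fails to be good with probability at most
\[
\sum_{\nu}\sum_{a} 2^{-(du+2)h_{n_\nu}(a)} \le \sum_\nu 2(16n_\nu)^{-(du+2)} \le \frac{2d}{16^{d+2}} \big(\min_\nu n_\nu\big)^{-u} \le \frac{1}{48}\big(\min_\nu n_\nu\big)^{-u}.
\]

\subsubsection*{Bounding One Direction.}
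Let $X$ be good, and fix test vectors as in \eqref{eq:net} and a direction $\nu$. Abbreviate $n=n_\nu$, $F=F_\nu$, $s=t^\nu$ and $t = \bigotimes_{\mu \ne \nu}t^\mu \in T_\nu$. Let $y_i = Q_t(i/(256n))$ for $i \in [n]$. This vector is non-increasing, and $\|y\|_F \le 512W_\nu$ by Lemma~\ref{lem:quantile}.

Each $w = w^{\nu,a}$ arises from $t$ by setting some coordinates to zero. Thus $|w_j| \le |t_j|$ for all $j$, and L\'evy's inequality gives $Q_w(\eta) \le Q_t(\eta/2)$ for all $\eta$. The quantile in \eqref{eq:good} is therefore at most $y_{2^a}$. Furthermore, the blocks before $I^\nu_a$ hold $2^a-1$ coordinates, so $|s_i| = s^*_{2^a}$ for $i \in I^\nu_a$. If $R_a$ denotes the set from \eqref{eq:good} for $(I^\nu_a,w^{\nu,a})$, we get
\begin{gather}
\label{eq:two}
|A_\nu| \le (K+1)\sum_a 2^a s^*_{2^a}\, y_{2^a} + \sum_a s^*_{2^a} \sum_{(i,j) \in R_a} \big|X^{(\nu)}_{ij}t_j\big| .
\end{gather}
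We bound both sums using the sets $G_a = \{l \in [n] : 2^{a-1} < l \le 2^a\}$. These are disjoint, $|G_a| \ge 2^{a-1}$, and every $l \in G_a$ has $s^*_l \ge s^*_{2^a}$ and $y_l \ge y_{2^a}$. Since $s^* \in B_\nu$, the first sum satisfies
\[
\sum_a 2^a s^*_{2^a}\, y_{2^a} \le 2\langle s^*,y\rangle \le 2\|y\|_F \le 1024\, W_\nu .
\]

For the second sum, note that the sets $R_a$ are disjoint because they lie in different rows, and that $|R_a| \le 2K|G_a|$. Split each $R_a$ into parts $R_{a,1},\dots,R_{a,2K}$ of size at most $|G_a|$. For $c \in [2K]$, form a vector $z^c \in \Reals^n$ as follows. For every $a$, place the numbers $|X^{(\nu)}_{ij}t_j|$ with $(i,j) \in R_{a,c}$ in distinct coordinates of $G_a$, and fill all unused coordinates with zeros. No position $(i,j)$ is used twice, so $(z^c)^* \le \Top_n((X^{(\nu)}_{ij}t_j)_{i,j})$ coordinatewise. Hence
\[
\sum_a s^*_{2^a} \sum_{(i,j) \in R_a} \big|X^{(\nu)}_{ij}t_j\big| \le \sum_{c=1}^{2K} \langle s^*,z^c\rangle \le \sum_{c=1}^{2K}\|z^c\|_F \le 2K H_\nu(X).
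\]
Inserting both bounds in \eqref{eq:two} and using $K=4du \ge 8$ gives $|A_\nu| \le du(5000W_\nu + 8H_\nu(X))$.

\subsubsection*{Conclusion.}
By \eqref{eq:net} and \eqref{eq:split}, every good $X$ satisfies \eqref{eq:whp}. This proves the second claim of the theorem.

For the expectation, take $u=1$. By Markov's inequality, $\sum_\nu H_\nu(X)$ exceeds $48$ times its mean with probability at most $1/48$. Therefore $\Pr[\|X\|>\lambda] \le 1/24$ for
\[
\lambda = 6^d d \sum_\nu \big(5000\,W_\nu + 384\, \E H_\nu(X)\big).
\]
Now $X$ is the sum of the independent symmetric tensors $X_{i_1 \dots i_d}\, e_{i_1} \otimes \dots \otimes e_{i_d}$, whose norms are $|X_{i_1\dots i_d}|\prod_\nu\|e_1\|_{F_\nu}$. Each of these norms is at most $H_1(X)$, as we see by choosing $t^\mu = \|e_1\|_{F_\mu}e_{i_\mu} \in B_\mu$ for $\mu \ge 2$. Lemma~\ref{lem:standard}(c) yields $\E\|X\| \le 6\lambda + 6\E H_1(X)$, which is the first claim for symmetric entries.

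Finally, if the entries only have mean zero, multiply them by independent random signs. This leaves each $H_\nu(X)$ unchanged. By Lemma~\ref{lem:standard}(a), it changes $\E\|X\|$ and each $W_\nu$ by a factor of at most two. The first claim follows in general.
\end{proof}

\subsubsection*{Discussion of Expression.}
The term $W_\nu$ measures the joint effect of many entries on a vector chosen in advance. The proof shows that it may be replaced by $\sup_{t \in T_\nu}\|(Q_t(i/(256n_\nu)))_i\|_{F_\nu}$, which only involves the laws of scalar sums. The term $H_\nu$ measures the gain from aiming the vector at unusually large fibers.

Neither can be dropped. For an $n \times n$ matrix of random signs and the $\ell_\infty \to \ell_1$ norm, we have $H_1=H_2=n$, whereas $W_1$ is of order $n^{3/2}$. For the opposite case, consider the $n \times n$ \emph{sparse sign matrix}, whose entries are random signs with probability $1/n$ and zero otherwise. For the spectral norm it has $W_1,W_2 \le 1$, whereas its longest column has length of order $\sqrt{\ln n/\ln\ln n}$.

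The term $H_\nu$ is often easy to compute. For instance, if $\|x\|_{F_1} = \|\Top_k(x)\|_2$ and $\|x\|_{F_2} = \|\Top_l(x)\|_2$, then $\|X\|$ is the largest spectral norm of a $k \times l$ submatrix, and $H_1(X) = \max_j \|\Top_k(X_{\cdot j})\|_2$. We now treat $\ell_p$ norms, using Khintchine's inequality $\|\sum_j x_j\eps_j\|_{L_q} \le \sqrt q\,\|x\|_2$ for $q \ge 1$.

\begin{proof}[Proof of Corollary~\ref{cor:matrix}]
Apply Theorems~\ref{thm:upper} and~\ref{thm:lower} with $F_1=\ell_q$ and $F_2=\ell_{p^*}$. Transposing $X$ swaps the two directions and replaces $(p,q)$ by $(q^*,p^*)$. This preserves $r$ and all conditions on the exponents, so it is enough to evaluate $H_1$ and $W_1$.

For (a), selecting $m$ entries amounts to selecting $k_j$ entries of column $j$, where $\sum_j k_j=m$. Hence
\[
H_1(X) = \max_{k_1+\dots+k_n=m}\ \sup_{\|t\|_p \le 1} \big\| \big( t_j \|\Top_{k_j}(X_{\cdot j})\|_q \big)_j \big\|_q .
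\]
The $\ell_p \to \ell_q$ norm of a diagonal matrix is the $\ell_\infty$ norm of its diagonal if $p \le q$, and the $\ell_r$ norm if $p>q$. This proves (a).

The lower bounds in (b) and (c) follow by testing on coordinate vectors. For the upper bounds, suppose first that $p \le 2$ and $p \le q<\infty$. Let $\|x\|_p=1$. Its $\lfloor q \rfloor$ largest coordinates have $\ell_1$ norm at most $q^{1/p^*}$. The other coordinates are at most $q^{-1/p}$ in absolute value, so they have $\ell_2$ norm at most $q^{1/2-1/p}$. Khintchine's inequality then gives $\|\sum_j x_j\eps_j\|_{L_q} \le 2q^{1/p^*}$. By symmetrization and the triangle inequality in $\ell_{q/p}$, every $t$ with $\|t\|_p \le 1$ has
\begin{gather}
\label{eq:type}
\E\|Xt\|_q \le 4q^{1/p^*}\, \E\Big(\sum_i \Big(\sum_j |X_{ij}t_j|^p\Big)^{q/p}\Big)^{1/q} \le 4q^{1/p^*}\,\E\Big(\sum_j |t_j|^p\|X_{\cdot j}\|_q^p\Big)^{1/p} \le 4q^{1/p^*}\Col .
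\end{gather}
With (a), this proves (b). It also bounds $W_1$ as required in (c) when $p \le 2$.

Next let $m=n$ and $2<p \le q<\infty$. Let $\rho$ and $\gamma$ be the largest Euclidean lengths of a row and of a column. For $\|t\|_p \le 1$, H\"older's inequality gives
\[
\sum_i\Big(\sum_j X_{ij}^2t_j^2\Big)^{q/2} \le \sum_i \|X_{i\cdot}\|_2^{q-2}\sum_j X_{ij}^2|t_j|^q \le \rho^{q-2}\gamma^2 \le (\rho+\gamma)^q .
\]
Symmetrization and Khintchine's inequality now give $W_1 \le 2\sqrt q\,\E(\rho+\gamma)$. Since $X$ is square and $p^*<2$, we have $\E\gamma=\E\rho \le \Row$. This proves the upper bound in (c).

Lastly let $p>q$ and take the sparse sign matrix. A Chernoff bound gives $\Col+\Row = O(\ln n)$. Each row has exactly one non-zero entry with probability at least $1/e$. For $t = n^{-1/p}(1,\dots,1)$, Jensen's inequality therefore gives $\E\|Xt\|_q \ge n^{1/q-1/p}/e$.
\end{proof}

The factors in (b) are optimal up to a universal constant. To see this, take a matrix of random signs with $m=\lfloor p^* \rfloor$ rows and let $n \to \infty$. Then $\Row = n^{1/p^*}$ and $\Col$ stays bounded. About a $2^{-m}$ fraction of the columns consist of ones only. Testing $X^T$ on $m^{-1/q^*}(1,\dots,1)$ thus gives $\E\|X\|_{p \to q} \ge (1/2-o(1))m^{1/q}\Row$. The other factor follows by transposing.

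\begin{proof}[Proof of Corollary~\ref{cor:tensor}]
The lower bound follows by testing on coordinate vectors. Since $q_\mu^* \le 2$ for all $\mu$, every $t \in T_\nu$ has $\|t\|_{q_\nu} \le \|t\|_2 \le 1$. The whole array $(X^{(\nu)}_{ij}t_j)_{i,j}$ therefore has $\ell_{q_\nu}$ norm at most $M_\nu$, so $H_\nu(X) \le M_\nu$. Applying \eqref{eq:type} to $X^{(\nu)}$ with $p=2$ gives $W_\nu \le 4\sqrt{q_\nu}\,\E M_\nu$. Theorem~\ref{thm:upper} completes the proof.
\end{proof}

\section{Lower Bound}
\label{sec:lower}
We turn to Theorem~\ref{thm:lower}. The bound $\E\|X\| \ge W_\nu$ is immediate from \eqref{eq:unfold}, so the task is to show that $\E\|X\| \ge \E H_\nu(X)/4$.

The difficulty is that the vector attaining $H_\nu(X)$ depends on $X$. However, the expression defining $H_\nu(X)$ does not change if we flip signs of entries or shuffle each fiber in direction $\nu$. We may therefore choose the vector first and draw the signs and shuffles afterwards. The proof then has two steps. The first uses the signs to show that each row contributes at least its largest term. The second uses the shuffles to show that the large terms are spread over many rows.

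\paragraph{Test Vector.}
Fix $\nu$ and write $n=n_\nu$ and $F=F_\nu$. Draw a uniform permutation $\pi_j$ of $[n]$ for each column $j$ of $X^{(\nu)}$, and a random sign $\eps_{ij}$ for each entry, all independent of each other and of $X$. Define a tensor $\tilde X$ by
\[
\tilde X^{(\nu)}_{ij} = \eps_{ij}\, X^{(\nu)}_{\pi_j(i),j}.
\]
The entries of $X$ are i.i.d., so shuffling does not change the law of $X$. Lemma~\ref{lem:standard}(a) then gives
\begin{gather}
\label{eq:shuffle}
\E\|\tilde X\| \le 2\E\|X\| .
\end{gather}
From now on we fix the outcome of $X$. As $T_\nu$ is compact, there is a $t \in T_\nu$ for which the array $z_{ij} = X^{(\nu)}_{ij}t_j$ has $\|\Top_n(z)\|_F = H_\nu(X)$.

\subsection{First step: removing cancellation}
Fix the permutations as well. Let $Z_i = \max_j |z_{\pi_j(i),j}|$ and let $j(i)$ be a column attaining this maximum. If we condition on the signs $\eps_{i,j(i)}$ for $i \in [n]$, then the $i$'th coordinate of $\tilde X^{(\nu)}t$ has conditional mean $\pm Z_i$. By \eqref{eq:unfold}, Jensen's inequality and the symmetry of $F$,
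\begin{gather}
\label{eq:jensen}
\E_\eps\|\tilde X\| \ge \E_\eps\|\tilde X^{(\nu)}t\|_F \ge \|Z\|_F .
\end{gather}

\subsection{Second step: spreading the large entries}
It remains to average over the permutations. We use the following variant of a combinatorial inequality of Kwapie\'n and Sch\"utt~\cite{KS}, which we prove in Section~\ref{sec:lowerin}.

\begin{restatable}{lemma}{lemspread}
\label{lem:spread}
Let $z \in \Reals^{n \times N}$, let $\pi_1,\dots,\pi_N$ be independent uniform permutations of $[n]$, and let $Z_i = \max_j|z_{\pi_j(i),j}|$. Then $\E\|Z\|_F \ge \|\Top_n(z)\|_F/2$ for every symmetric norm $F$ on $\Reals^n$.
\end{restatable}

\paragraph{Proof of Theorem~\ref{thm:lower}.}
\begin{proof}
By \eqref{eq:jensen} and Lemma~\ref{lem:spread}, we have $\E_{\pi,\eps}\|\tilde X\| \ge H_\nu(X)/2$ for every outcome of $X$. Taking the expectation over $X$ and using \eqref{eq:shuffle} gives $\E\|X\| \ge \E H_\nu(X)/4$. We noted above that $\E\|X\| \ge W_\nu$.
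\end{proof}

\section{Counting Inequalities}

\subsection{Inequalities for the Upper Bound}
\label{sec:upperin}
We restate each of the deferred lemmas before its proof, starting with the one on staircases.

\lemstair*

\begin{proof}
For (a), let $\|\cdot\|_B$ be the norm with unit ball $B$. Since $0$ is the midpoint of $x$ and $-x$, we may assume $x \ne 0$. By symmetry we may also assume $|x_1| \ge \dots \ge |x_n|$. Put $\rho=|x_1|$, and let $v_a$ be the largest integer $v \le 2a$ with $\rho2^{-v} \ge |x_{2^a}|$. Then $0=v_0 \le v_1 \le \dots \le v_L$, so setting $t_i = 2^{-v_a}$ for $i \in P_a$ defines a staircase.

By maximality of $v_a$, either $v_a=2a$ or $\rho2^{-v_a}<2|x_{2^a}|$. Every $i \in P_a$ has $\lceil i/2\rceil \le 2^a \le i$, and hence
\[
|x_i| \le \rho t_i \le 2|x_{\lceil i/2\rceil}| + \rho4^{-a}.
\]
Splitting into odd and even $i$ shows that the vector $(x_{\lceil i/2\rceil})_{i \in [n]}$ has norm at most $2$. The vector equal to $\rho4^{-a}$ on each $P_a$ has norm at most $\rho\|e_1\|_B\sum_a 2^{-a} \le 2$. Thus $\|\rho t\|_B \le 6$. Now $x$ lies in the box $\prod_i[-\rho t_i,\rho t_i]$. Each vertex of this box is $\rho$ times a staircase and has the same norm as $\rho t$, which proves (a).

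For (b), if $a<L$ then $\log_2(16n/2^a) \ge 5$, so
\[
\frac{h_n(a+1)}{h_n(a)} = 2\Big(1-\frac{1}{\log_2(16n/2^a)}\Big) \ge \frac85 .
\]
As $h_n(0)=\log_2(16n) \ge 4$, it follows that $h_n(a+1) \ge h_n(a)+1$ and that $\sum_{b \le a}h_n(b) \le 3h_n(a)$.

Since $|P_b| \le 2^b \le n$, there are at most $(en/2^b)^{2^b}$ choices for the block $I_b$. There are at most $2^{2^b}$ choices for the signs on it, and at most $2b+1 \le 2^{2^b}$ choices for $v_b$. The product of these three numbers is at most $(4en/2^b)^{2^b} \le 2^{h_n(b)}$. This bounds the number of blocks, and multiplying over $b \le a$ bounds the number of $a$-heads.
\end{proof}

Next we count the restarts.

\lemcount*

\begin{proof}
Consider one row $i$. Put $\tau_0=0$. Given $\tau_l<\infty$, let $\tau_{l+1}$ be the smallest $j$ with $\tau_l<j \le N$ and
\[
|\xi_{i,\tau_l+1}+\dots+\xi_{i,j}|>\lambda .
\]
If there is no such $j$, let $\tau_{l+1}$ and all later times be $\infty$. Let $R_i$ be the set of finite values among $\tau_1,\tau_2,\dots$. Removing $R_i$ from $[N]$ leaves $|R_i|+1$ intervals, some of which may be empty. By the choice of the $\tau_l$, the sum of the $\xi_{ij}$ over each interval is at most $\lambda$ in absolute value. Hence
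\begin{gather}
\label{eq:row}
\Big|\sum_j\xi_{ij}\Big| \le (|R_i|+1)\lambda + \sum_{j \in R_i}|\xi_{ij}| .
\end{gather}

The event $\tau_l=j$ depends only on $\xi_{i,1},\dots,\xi_{i,j}$. On this event, $\tau_{l+1}$ is finite only if some partial sum of $\xi_{i,j+1},\dots,\xi_{i,N}$ exceeds $\lambda$ in absolute value. The latter event is independent of the former. By L\'evy's inequality, applied to the row in the order $j+1,\dots,N,1,\dots,j$, it has probability at most $2\eta$. Summing over $j$ gives $\Pr[\tau_{l+1}<\infty] \le 2\eta\,\Pr[\tau_l<\infty]$. Thus $\Pr[|R_i| \ge l] \le (2\eta)^l$ for all $l \ge 0$.

If $\sum_i|R_i| \ge M$, then there are integers $l_i \ge 0$ with $\sum_i l_i=M$ and $|R_i| \ge l_i$ for all $i \in I$. The number of sequences of non-negative integers with this sum is $\binom{M+|I|-1}{M} \le 4^M$. The rows are independent, so
\[
\Pr\Big[\sum_{i \in I}|R_i| \ge M\Big] \le 4^M(2\eta)^M = (8\eta)^M .
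\]
Outside this event, we take $R=\{(i,j): i \in I,\ j \in R_i\}$ and sum \eqref{eq:row} over $i \in I$.
\end{proof}

Both remaining lemmas rest on the fact that a symmetric norm can be bounded from below one level set at a time.

\begin{lemma}
\label{lem:levels}
Let $y_1 \ge \dots \ge y_n \ge 0$, let $c>0$, and let $Z$ be a random vector in $\Reals^n$. Suppose that
\[
\E\min\big\{k,\ |\{i : |Z_i| \ge y_k\}|\big\} \ge ck \qquad \text{for all } k \in [n].
\]
Then $\E\|Z\|_F \ge c\|y\|_F$ for every symmetric norm $F$ on $\Reals^n$.
\end{lemma}

\begin{proof}
Choose $s$ in the dual unit ball with $\langle s,y\rangle=\|y\|_F$. By the rearrangement inequality we may assume $s=s^*$. Let $\varphi(k)=s_1+\dots+s_k$, with $\varphi(0)=0$. As $s$ is non-negative and non-increasing, we have $\varphi(l) \ge \varphi(k)\min\{k,l\}/k$ for all $k \in [n]$ and $0 \le l \le n$. For $x \in \Reals^n$, let $N_x(\lambda)=|\{i:|x_i| \ge \lambda\}|$. Then
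\[
\|x\|_F \ge \langle s,x^*\rangle = \int_0^\infty\varphi(N_x(\lambda))\,d\lambda,
\]
with equality for $x=y$. Fix $\lambda>0$ and put $k=N_y(\lambda)$. If $k \ge 1$, then $\lambda \le y_k$, so $N_Z(\lambda) \ge N_Z(y_k)$, and the hypothesis gives $\E\varphi(N_Z(\lambda)) \ge c\varphi(k)$. This inequality is trivial if $k=0$. Integrating it over $\lambda$ proves the lemma.
\end{proof}

\lemquantile*

\begin{proof}
By minimality in the definition of $Q_Y$, we have $\Pr[|Y| \ge Q_Y(\eta)] \ge \eta$. The number of $i$ with $|Y_i| \ge y_k$ therefore stochastically dominates a binomial random variable $D$ with $n$ trials and mean $k/256$. For all integers $l \ge 0$ and $k \ge 1$,
\[
\min\{k,l\} \ge l-\frac{l(l-1)}{2k}.
\]
This is clear for $l \le k$. For $l>k$ it is equivalent to $(l-k)^2+k^2 \ge l$, which holds because $(l-k)^2 \ge l-k$ and $k^2 \ge k$. Since $\E[D(D-1)] \le (\E D)^2$, we obtain
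\[
\E\min\{k,D\} \ge \E D-\frac{(\E D)^2}{2k} \ge \frac{k}{512}.
\]
Now apply Lemma~\ref{lem:levels} with $c=1/512$.
\end{proof}

\subsection{Inequalities for the Lower Bound}
\label{sec:lowerin}
It remains to prove the lemma used in the second step of Section~\ref{sec:lower}.

\lemspread*

\begin{proof}
Let $y=\Top_n(z)$ and fix $k \in [n]$. Mark $k$ distinct positions of $z$ that hold the absolute values $y_1,\dots,y_k$. The shuffle moves position $(i,j)$ to row $\pi_j^{-1}(i)$. Two marked positions in the same column never move to the same row. Two in different columns do so with probability $1/n$.

The number of rows that receive a marked position is at most $k$, and at least $k$ minus the number of colliding pairs. Its expectation is thus at least $k-\binom k2/n \ge k/2$. Every such row $i$ has $Z_i \ge y_k$, so Lemma~\ref{lem:levels} applies with $c=1/2$.
\end{proof}

\end{document}
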